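# Sum-of-squares lower bounds at the spectral threshold for sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Banks, Kleinberg and Moore conjectured that no constant degree of the sum-of-squares (SoS) hierarchy refutes $k$-colourability of a random $d$-regular graph below the Kesten–Stigum threshold $d=(k-1)^2+1$. We prove this. We also show that the lower bound extends to $d=(4-o(1))k^2$, which is asymptotically optimal. For independent set and Max-Cut we match the spectral bound to leading order in $d$, at every constant SoS degree. The lower bounds hold for all bounded-degree graphs of sufficiently large girth.

## 1. Introduction

Let $H$ be a finite graph, with loops allowed, on a colour set $\Sigma$. An *$H$-colouring* of $G$ is a homomorphism $G\to H$. It is described by variables $X_{v,a}$ and the axioms
$$X_{v,a}^2-X_{v,a},\qquad X_{v,a}X_{v,b}\ (a\ne b),\qquad \sum_aX_{v,a}-1,\qquad X_{u,a}X_{v,b}\ (uv\in E(G),\ ab\notin E(H)).$$
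A *degree-$2D$ pseudoexpectation* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $2D$ such that:

- $\tilde{\mathbb E}1=1$;
- $\tilde{\mathbb E}[qh]=0$ whenever $h$ is an axiom and $\deg(qh)\le 2D$;
- $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le D$.

Its existence rules out SoS refutations of degree $2D$.

Let $\chi_D(G)$ be the least $k$ for which such a functional exists with $H=K_k$. Let $\alpha_D(G)$ and $\mathrm{cut}_D(G)$ be the degree-$2D$ SoS values of the independence ratio and of the maximum fraction of cut edges. Throughout, $d\ge3$ and $\lambda=2\sqrt{d-1}$.

### Previous results

Let $G$ be a random $d$-regular graph. Hoffman's eigenvalue bounds have degree-2 SoS proofs, and the least eigenvalue of $G$ is at least $-\lambda-o(1)$ with high probability (w.h.p.) [F]. Hence, w.h.p.,
$$\chi_D\ge 1+\frac d\lambda-o(1),\qquad \alpha_D\le\frac{\lambda}{d+\lambda}+o(1),\qquad \mathrm{cut}_D\le\frac12+\frac{\lambda}{2d}+o(1).\tag{1}$$
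The true chromatic number is about $d/(2\ln d)$, which is far larger. The question is whether higher SoS degree substantially improves (1). To my knowledge, the best results for constant $d$ are as follows.

- **Colouring.** Banks, Kleinberg and Moore [BKM] proved that degree 2 fails when $k>2+d/\lambda$, and made the conjecture above. Banks and Trevisan [BT] found the degree-2 threshold for $G(n,d/n)$. They asked whether constantly many SoS rounds can succeed all the way down to the Kesten–Stigum threshold.
- **Independent set.** Kothari, Potechin and Xu [KPX] proved $\alpha_D\ge c/(D^4\sqrt d)$ on $G(n,d/n)$ for large $d$. They left open whether the dependence on $D$ can be removed.
- **Max-Cut.** The value $\frac12+(1-o_d(1))/\sqrt d$ is known for degree 2 [MS] and degree 4 [MRX].
- **Conditional results.** Asymptotic optimality of (1) follows from conjectures on detecting equitable partitions and Ramanujan lifts [BBKMW, KY]. Yu [Y] lists higher-degree SoS lower bounds on random regular graphs of constant degree as an open problem.

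### New results

**Theorem 1.** For all $d\ge3$, $D\ge1$ and $\varepsilon>0$ there is $g$ such that every finite graph $G$ of maximum degree at most $d$ and girth at least $g$ satisfies:

- (a) $\chi_D(G)\le k$ whenever $k\ge3$ and $d\le(k-1)(4k-5)$;
- (b) $\alpha_D(G)\ge\frac{\lambda-1}{d+\lambda-1}-\varepsilon$;
- (c) $\mathrm{cut}_D(G)\ge\frac12+\frac{\lambda-2}{2d}-\varepsilon$.

**Corollary 2.** Fix $D$, and let $G$ be a random $d$-regular graph.

- (a) If $k\ge4$ and $d\le(k-2)(4k-9)$, then $\chi_D(G)\le k$ w.h.p. The conjecture of [BKM] on $k$-colourability holds for every $k\ge3$.
- (b) W.h.p. $\frac{\sqrt d}{2}+1<\chi_D(G)<\frac{\sqrt d}{2}+\frac{13}4$, and the bounds of Theorem 1(b),(c) hold for every fixed $\varepsilon$.
- (c) Degree-$2D$ SoS refutes 3-colourability with probability tending to one if and only if $d\ge15$.

**Corollary 3.** Fix $D$ and a large constant $d$. W.h.p. $G(n,d/n)$ satisfies
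$$\chi_D\le\left(\tfrac12+o_d(1)\right)\sqrt d,\qquad \alpha_D\ge\frac{2-o_d(1)}{\sqrt d},\qquad \mathrm{cut}_D\ge\frac12+\frac{1-o_d(1)}{\sqrt d}.$$
Neither the $o_d(1)$ terms nor the required size of $d$ depend on $D$.

These results are for arbitrary fixed $D$; I do not prove polynomial degree lower bounds. I also do not treat the block-model variant in [BKM], which has a global equality axiom.

### Method

The starting point is the construction of Ghosh and Tulsiani [GT] for the Sherali–Adams hierarchy. They propagate a constant-size template solution along the trees of a locally tree-like instance. They make the local distributions *exactly* consistent by averaging over partitions into clusters of small diameter and treating the clusters independently.

We follow this scheme with signed weights. A moment is a sum over partitions into blocks of small diameter, and each block contributes a cumulant of the tree process. The additional difficulty is positive semidefiniteness, which we obtain in three steps.

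1. On the infinite tree, the resulting moment matrix is uniformly positive definite (§5).
2. On a graph of large girth it may have negative directions, but these are controlled by a positive semidefinite matrix with tiny diagonal (§6).
3. Adding Gaussian noise with that covariance to the cumulants restores positivity and barely changes local statistics (§7).

The templates come from [BBKMW, KY]. The closure argument in §3 adapts ideas from algebraic lower bounds for colouring [RT, CRNPR]. The estimates in §5 are related to work of Huang and Mossel [HM] on broadcast processes, but are proved here from scratch.

## 2. The general theorem and its consequences

Call $o\in\Sigma$ a *hub* if every colour $a$ has a common neighbour $\nu(a)$ with $o$. For example, $K_k$ has a hub when $k\ge3$.

A *star law* is a distribution $p$ on the $H$-colourings of the star $K_{1,d}$ such that:

- $p$ has full support on these colourings;
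- $p$ is invariant under permutations of the leaves;
- the (centre, leaf) marginal $p(a,b)$ is symmetric.

Propagating $p$ outward from an edge gives an automorphism-invariant random $H$-colouring $\mu$ of the $d$-regular tree $\mathbb T$. On a finite subtree $W$ together with its neighbours, its law is
$$\mu(x)=\prod_{v\in W}p(x_v;x_{N(v)})\Big/\prod_{uv\in E(W)}p(x_u,x_v).\tag{2}$$
Given the colours at both ends of an edge, the two sides of that edge are independent. Along a path, the coloured directed edges form a Markov chain with stationary law $p(a,b)$ and transition matrix
$$Q\big((a,b),(b,c)\big)=p(\text{second leaf}=c\mid \text{centre}=b,\ \text{first leaf}=a).$$
Call $p$ *subcritical* if $1$ is an algebraically simple eigenvalue of $Q$ and all other eigenvalues have modulus less than $(d-1)^{-1/2}$.

**Theorem 4.** Suppose $H$ has a hub and $p$ is a subcritical star law. For all $D$ and $\varepsilon>0$ there is $g$ with the following property. Every finite $d$-regular graph of girth at least $g$ has a degree-$2D$ pseudoexpectation for $H$-colouring such that $|\tilde{\mathbb E}m-\mathbb E_pm|\le\varepsilon$ for every monomial $m$ of degree at most $2D$ supported on a star.

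We prove this in §§3–7. First we derive its consequences.

A *template* is a nonnegative integer matrix $\Lambda$ on $\Sigma$ with row sums $d$, such that:

- $\pi_a\Lambda(a,b)=\pi_b\Lambda(b,a)$ for some positive probability vector $\pi$;
- apart from a simple eigenvalue $d$, all eigenvalues lie in $(-\lambda,\lambda)$.

**Lemma 5.** Let $H$ be the support graph of a template $\Lambda$, and put $P=\Lambda/d$. There is a subcritical star law with $p(a,b)=\pi_aP(a,b)$.

*Proof.* Draw the centre colour $a$ from $\pi$. With probability $1-\eta$, colour the leaves by a uniformly random arrangement containing exactly $\Lambda(a,b)$ copies of each $b$. Otherwise colour them independently from $P(a,\cdot)$. For $0<\eta<1$ this is a star law. With $\beta=(1-\eta)/(d-1)$,
$$Q((a,b),(b,c))=(1+\beta)P(b,c)-\beta\mathbf 1[c=a].$$

The functions of $p$-mean zero form a $Q$-invariant complement of the constants. Let $\varphi$ be an eigenfunction of mean zero, with eigenvalue $z\neq\pm\beta$. Put $\psi(b)=\sum_cP(b,c)\varphi(b,c)$. The eigenvalue equation reads $z\varphi(a,b)+\beta\varphi(b,a)=(1+\beta)\psi(b)$. Combining it with the same equation for $(b,a)$ gives
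$$(z^2-\beta^2)\varphi(a,b)=(1+\beta)\big(z\psi(b)-\beta\psi(a)\big).$$
So $\psi$ is nonconstant. Averaging over $b\sim P(a,\cdot)$ gives $(z^2+\beta)\psi=(1+\beta)zP\psi$. Hence $z\ne0$, and
$$z^2-(1+\beta)\zeta z+\beta=0$$
for an eigenvalue $\zeta$ of $P$ with $|\zeta|<\lambda/d$. The discriminant is negative at $\eta=0$, and so also for small $\eta$. Then $|z|=\sqrt\beta<(d-1)^{-1/2}$. The excluded values $\pm\beta$ are smaller still. ∎

**Proof of Theorem 1.** We may assume that $G$ is regular, of any prescribed degree $d'\ge d$. To see this, list the $m$ missing half-edges of $G$. Take a properly $m$-edge-coloured, $m$-regular bipartite graph of girth at least $g$. Put a copy of $G$ at each of its vertices, and join the $i$-th half-edges along each edge of colour $i$. The result is $d'$-regular with girth at least $g$, and its pseudoexpectations restrict to $G$.

Now apply Lemma 5 and Theorem 4 to the following templates. Each support graph has a hub, and each nontrivial eigenvalue equals $-j$.

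(a) It suffices to treat the least admissible $k$. Let $j=4k-5$, let $d'=(k-1)j$, and let $\Lambda$ be $j$ times the adjacency matrix of $K_k$. This is a template for degree $d'$, since $4(d'-1)-j^2=j-4>0$.

(b) Let $j=\lceil\lambda\rceil-1$ and $\Lambda=\begin{pmatrix}d-j&j\\ d&0\end{pmatrix}$. The second colour forms an independent set and has probability $j/(d+j)$.

(c) Choose $j\equiv d\pmod 2$ with $\lambda-2\le j<\lambda$, and let $\Lambda=\frac12\begin{pmatrix}d-j&d+j\\ d+j&d-j\end{pmatrix}$. An edge is cut with probability $\frac12+\frac j{2d}$. ∎

**Proof of Corollary 2.** We use two standard facts [W]. For fixed $g$, w.h.p. there are $o(n)$ cycles shorter than $g$, and they are pairwise disjoint and nonadjacent. Also, the girth is at least $g$ with probability bounded away from zero.

Delete one vertex from each short cycle and apply Theorem 1. The deleted vertices cost one additional colour and $o(1)$ in the other objectives. This proves the first claim of (a).

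For $k\ge4$ we have $(k-1)^2\le(k-2)(4k-9)$, so the conjecture follows. For $k=3$ the conjecture concerns $d\le4$. There $G$ is w.h.p. 3-colourable, by Brooks' theorem and [SW].

For (b), the integer $q=\lceil\sqrt d/2+1/4\rceil$ satisfies $q(4q-1)\ge d$, so $\chi_D\le q+2$ w.h.p. The lower bound is (1).

For (c), Theorem 1(a) applies with probability bounded away from zero when $d\le14$. When $d\ge15$ we have $1+d/\lambda>3$, and (1) applies. ∎

**Proof of Corollary 3.** Delete all vertices of degree above $d+d^{2/3}$ and all vertices on cycles shorter than $g$. W.h.p. this removes a fraction $e^{-\Omega(d^{1/3})}$ of the vertices and of the edges. Apply Theorem 1 to the remaining graph.

The expected number of $s$-sets spanning at least $3s/2$ edges is at most $(Cd^{3/2}\sqrt{s/n})^s$. The sum over $1\le s\le e^{-\Omega(d^{1/3})}n$ is $o(1)$. So w.h.p. the deleted vertices induce a 2-degenerate graph, and three additional colours suffice for them. ∎

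## 3. A local normal form

Fix $d,H,p,D$, and put $r=(d+1)D$. The word "bounded" and the positive constants $c,C$ refer only to these parameters. Distances, diameters and neighbourhoods of monomials or lists of variables are those of their vertex sets.

Let $\Gamma$ be either $\mathbb T$ or a finite $d$-regular graph of girth at least $g$. All vertex sets $U,W$ in this section have bounded size. We take $g$ so large that their 10-neighbourhoods induce forests.

Fix a proper vertex colouring $\mathrm{lev}:V(\Gamma)\to\{1,\dots,d+1\}$ and a total order on the variables. All bounds will be uniform in these choices. Give $X_{v,a}$ *weight* $\mathrm{lev}(v)$. Order monomials first by total weight and then lexicographically. A polynomial of degree at most $D$ has weight at most $r$.

Let $I_U$ be the ideal of polynomials in the variables of $U$ that vanish on all $H$-colourings of $\Gamma[U]$. A monomial is *$U$-standard* if it is not congruent modulo $I_U$ to a linear combination of smaller monomials. These monomials are multilinear and closed under taking divisors. They form a basis for the functions on $H$-colourings of $\Gamma[U]$. Let $\mathrm{NF}_U$ denote expansion in this basis. It does not increase weight.

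Call $U$ *closed* if:

1. whenever $u\in U$ is adjacent to $w\notin U$, we have $\mathrm{lev}(w)>\mathrm{lev}(u)$;
2. distinct components of $\Gamma[U]$ are at distance at least 10.

Every set $S$ of at most $2r$ vertices lies in a closed set that is within distance $K:=2r(d+4)$ of $S$ and whose components all meet $S$. We call such a set a *closure* of $S$. To construct one, add all vertices reachable by level-decreasing paths, which have length at most $d$. If two components are now at distance less than 10, add a shortest path between them and repeat. Each repetition reduces the number of components.

**Extending colourings.** Let $U$ be closed, and let $N_i(U)$ be the set of vertices at distance exactly $i$ from $U$. By condition 2 and the girth assumption, each of $N_1,N_2,N_3$ is independent. Moreover, each $w\in N_1$ has a unique neighbour $u(w)\in U$.

Put $o'=\nu(o)$ and $o''=\nu(o')$, so that $o,o',o''$ are pairwise adjacent. Extend an $H$-colouring $\alpha$ of $U$ by
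$$w\mapsto\nu(\alpha_{u(w)})\ \text{ on }N_1,\qquad o\ \text{ on }N_2,\qquad o''\ \text{ on }N_3.\tag{3}$$
On the rest of any surrounding induced forest, use a fixed proper 2-colouring by $o,o'$. The result is an $H$-colouring.

**Lemma 6.** If $U$ is closed and $U\subseteq W$, then $\mathrm{NF}_W=\mathrm{NF}_U$ on polynomials in the variables of $U$.

*Proof.* The extension (3) defines a substitution $\sigma$. It fixes the variables of $U$. It replaces each variable at $w\in N_1$ by a sum of variables at $u(w)$, and every other variable by a constant. It maps $I_W$ into $I_U$, and it strictly lowers the weight of any monomial not supported in $U$.

Suppose a $U$-standard monomial were congruent modulo $I_W$ to a combination of smaller monomials. Applying $\sigma$ would give such a congruence modulo $I_U$, a contradiction. So $U$-standard monomials are $W$-standard. Since $I_U\subseteq I_W$, the lemma follows. ∎

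For a monomial $m$ of weight at most $2r$, define $\mathrm{NF}(m)=\mathrm{NF}_U(m)$, where $U$ is any bounded closed set containing its vertices. Two choices of $U$ give the same result, by Lemma 6 applied to their union. Extend $\mathrm{NF}$ linearly.

Call $m$ *standard* if $\mathrm{NF}(m)=m$. We write a standard monomial as $X_B$, where $B$ is its set of variables. Let $\mathcal B_s$ be the family of such sets of weight at most $s$. It is closed under subsets. In total weight at most $2r$ we have:

- **(N1)** $\mathrm{NF}(m)$ has bounded coefficients and is supported within distance $K$ of $m$.
- **(N2)** $\mathrm{NF}$ annihilates multiples of axioms. If $f,f'$ have weight at most $r$, then $\mathrm{NF}(ff')=\mathrm{NF}(\mathrm{NF}(f)\,\mathrm{NF}(f'))$.
- **(N3)** If $m,m'$ are at distance at least $2K+10$, then $\mathrm{NF}(mm')=\mathrm{NF}(m)\,\mathrm{NF}(m')$.

For (N1), there are only finitely many types of closures, including their levels and variable orders. For (N2), reduce to monomials and compute in one closed set containing the relevant closures.

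For (N3), the union of the two closures is closed and has no edge between its two parts. Every standard monomial of the union is a product of standard monomials of the parts. Counting dimensions shows that all such products are standard.

## 4. Functionals defined by partitions

For any real numbers $\kappa=(\kappa_A)_{\emptyset\ne A\in\mathcal B_{2r}}$, define
$$E_\kappa[X_B]=\sum_{\mathcal P\text{ partition of }B}\ \prod_{A\in\mathcal P}\kappa_A,\qquad E_\kappa[f]=E_\kappa[\mathrm{NF}(f)].$$
Then $E_\kappa1=1$, and $E_\kappa$ satisfies all axioms exactly. We say that $\kappa$ has *range* $L$ if $\kappa_A=0$ whenever $\operatorname{diam}A>L$.

Let $Y$ be a list of variables, with repetitions allowed, of total weight at most $2r$. Write $c_\kappa(Y)$ for its joint cumulant under $E_\kappa$, defined by the usual moment–cumulant formula. Thus $c_\kappa(B)=\kappa_B$ for standard $B$. We use the standard algebraic fact that a cumulant vanishes if the moments of all sublists factor across a nontrivial splitting of the list.

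On $\mathbb T$, let $\tau(Y)$ be the number of edges of the smallest subtree containing $Y$.

**Lemma 7.** The cumulant $c_\kappa(Y)$ is a polynomial, with bounded degree and coefficients, in those $\kappa_A$ for which $A$ lies in the $K$-neighbourhood of $Y$. Moreover:

- (a) If $\kappa$ has range $L$, then $c_\kappa(Y)=0$ whenever $\operatorname{diam}Y>L^*:=2r(L+2K+10)$.
- (b) On $\mathbb T$, if $|\kappa_A|\le C\theta^{\tau(A)}$ for all $A$, where $0<\theta<1$, then $|c_\kappa(Y)|\le C'\theta^{\tau(Y)}$. Here $C'$ may also depend on $C$ and $\theta$.

*Proof.* The first assertion follows from (N1).

Suppose $Y$ splits into two nonempty lists at distance at least $2K+10$. Set to zero every $\kappa_A$ for which $A$ meets the $K$-neighbourhoods of both lists. By (N3) the moments then factor, so the cumulant vanishes. Therefore every monomial of the polynomial $c_\kappa(Y)$ contains such a factor $\kappa_A$.

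If $\operatorname{diam}Y>L^*$, there is a splitting at distance greater than $L+2K+10$. This gives (a).

For (b), consider a monomial $\kappa_{A_1}\cdots\kappa_{A_j}$ that occurs. By the previous observation, the subtrees spanned by the $A_i$ and the balls of radius $K+5$ around the entries of $Y$ have connected union. Hence $\tau(Y)\le\sum_i\tau(A_i)+O(1)$. ∎

Let $\mathcal V$ be the span of $\{X_B:B\in\mathcal B_r\}$, with these monomials declared orthonormal. Let $\partial_A$ denote differentiation with respect to all variables in $A$. These operators commute and are nilpotent on $\mathcal V$. Put
$$\Delta_\kappa=\sum_A\kappa_A\partial_A,\qquad w_B=e^{-\Delta_\kappa}X_B,\qquad M_\kappa(B,B')=E_\kappa[w_Bw_{B'}]\quad(B,B'\in\mathcal B_r).$$
The $w_B$ are the Wick polynomials of $E_\kappa$. If $\deg f\le D$ and $a=\mathrm{NF}(f)$, then (N2) gives
$$E_\kappa[f^2]=\langle e^{\Delta_\kappa}a,\ M_\kappa\, e^{\Delta_\kappa}a\rangle.\tag{4}$$

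We also have the classical Wick formula
$$M_\kappa(B,B')=\sum_{\mathcal P}\prod_{Y\in\mathcal P}c_\kappa(Y),\tag{5}$$
where $\mathcal P$ ranges over partitions of the disjoint union $B\sqcup B'$ in which every block meets both sides.

To verify (5), introduce commuting variables $s_i$ for $i\in B$ and $t_j$ for $j\in B'$, each of square zero. Let $c(s,t)$ be the cumulant generating function of $B\sqcup B'$. Then $\sum_{A\subseteq B}s^Aw_A=\exp(s\cdot X-c(s,0))$, and similarly for $B'$. So $M_\kappa(B,B')$ is the top coefficient of $\exp(c(s,t)-c(s,0)-c(0,t))$, which is (5).

## 5. Positivity on the tree

In this section $\Gamma=\mathbb T$. Let $\kappa^\mu$ be the true cumulants of $\mu$, so that $E_{\kappa^\mu}=\mathbb E_\mu$. By subcriticality, fix $0<\theta<(d-1)^{-1/2}$ such that $|Q^\ell(e,e')-p(e')|\le C\theta^\ell$ for all $\ell,e,e'$.

**Lemma 8.**

- (a) $|c_{\kappa^\mu}(Y)|\le C\theta^{\tau(Y)}$.
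- (b) The restriction of any $H$-colouring of $\mathbb T$ to a set of bounded size has $\mu$-probability at least $c$.

*Proof.* Split the subtree spanned by the given vertices at those vertices and at its branch points. This produces boundedly many paths. From each path $v_0,\dots,v_\ell$ with $\ell\ge4$, delete $v_2,\dots,v_{\ell-2}$. The remaining subtrees $F_i$ have bounded total size. By the Markov property, their joint law is
$$\prod_i\mu(x_{F_i})\prod_j(1+R_j),\qquad 1+R_j=\frac{Q^{\ell_j-1}(e_j,e_j')}{p(e'_j)}.\tag{6}$$
Here $e_j,e_j'$ are the coloured first and last edges of the $j$-th long path. We have $|R_j|\le C\theta^{\ell_j}$, and $R_j$ has $p$-mean zero in each argument.

For (a), replace $R_j$ by $z_jR_j$. Summing out leaf pieces successively shows that the resulting signed measure has mass one. Its cumulant is a polynomial of bounded degree in the $z_j$. The coefficient of $\prod z_j^{n_j}$ is at most $C\prod\theta^{n_j\ell_j}$ in absolute value. When $z_j=0$, the measure factors across path $j$, so the cumulant vanishes. Thus every monomial contains every $z_j$. Now set all $z_j=1$.

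For (b), evaluate (6) at the given colouring. All factors are positive. The positive entries of the powers of $Q$ are uniformly bounded below, because $Q^\ell(e,e')\to p(e')>0$. ∎

**Lemma 9.** Let $0<\theta'<(d-1)^{-1/2}$ and $1\le i,j\le r$. The matrix with entries $(\theta')^{\tau(\mathbf u,\mathbf v)}$, indexed by $\mathbf u\in\mathbb T^i$ and $\mathbf v\in\mathbb T^j$, is bounded on $\ell^2$.

*Proof.* Put $b=d-1$ and root the tree. Let $T(\mathbf u)$ be the edge set of the union of the paths from the root to the entries of $\mathbf u$. We apply the Schur test with weight $\omega(\mathbf u)=b^{-|T(\mathbf u)|/2}$.

Fix $\mathbf u$, and write
$$s=\tau(\mathbf u,\mathbf v),\qquad m=|T(\mathbf v)\setminus T(\mathbf u)|,\qquad m'=|T(\mathbf u)\setminus T(\mathbf v)|.$$
Each edge in the symmetric difference separates an entry of $\mathbf u$ from an entry of $\mathbf v$. So $m+m'\le s$, and $\omega(\mathbf v)/\omega(\mathbf u)\le b^{s/2-m}$.

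To count the $\mathbf v$ with given $s$ and $m$, add their root paths to $T(\mathbf u)$ one at a time. The attachment point of $v_t$ lies on the path from $v_t$ to $u_1$, so it is within distance $s$ of $u_1$. The current tree is a union of at most $2r$ paths, so there are at most $2r(2s+1)$ possible attachment points. A new segment of length $m_t$ has at most $2b^{m_t}$ choices, and $\sum m_t=m$. The count is therefore at most $C(s+1)^{2r}b^m$. Hence
$$\sum_{\mathbf v}(\theta')^{\tau(\mathbf u,\mathbf v)}\,\omega(\mathbf v)\le C\omega(\mathbf u)\sum_{s\ge0}(s+1)^{2r+1}(\theta'\sqrt b)^s.$$
The series converges. The same estimate holds with $\mathbf u$ and $\mathbf v$ exchanged. ∎

Let $\kappa^L$ agree with $\kappa^\mu$ on sets of diameter at most $L$ and vanish on all other sets.

**Lemma 10.** We have $\|M_{\kappa^\mu}\|\le C$. Also $\|M_{\kappa^L}-M_{\kappa^\mu}\|\to0$ as $L\to\infty$, uniformly in the levels and the variable order.

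*Proof.* By Lemmas 7(b) and 8(a), the cumulants of both functionals are at most $C\theta^{\tau(Y)}$ in absolute value, uniformly in $L$. Fix $\theta<\theta'<(d-1)^{-1/2}$.

List the variables of each $B$ in order. For a fixed partition pattern in (5), the kernel $\prod_{Y\in\mathcal P}(\theta')^{\tau(Y)}$ is, up to the finitely many colour choices, a submatrix of a tensor product of matrices from Lemma 9. It is therefore bounded. Entrywise domination gives the first claim.

The cumulants of the two functionals agree when $\operatorname{diam}Y\le L-2K$. So for each pattern, the difference of the two terms is at most $C(\theta/\theta')^{L-2K}$ times this kernel in absolute value. This gives the second claim. ∎

**Lemma 11.** $M_{\kappa^\mu}\succeq cI$.

*Proof.* We construct test functions that read off the top-weight Wick coefficients.

For nonempty $B\in\mathcal B_r$, choose a closure $U=U(B)$ with components $U_i$. The part $B_i$ of $B$ in $U_i$ is nonempty and $U_i$-standard. Choose real weights $s_i(\alpha)$ on the $H$-colourings of $U_i$ such that
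$$\sum_\alpha s_i(\alpha)X_A(\alpha)=\mathbf 1[A=B_i]\qquad\text{for all $U_i$-standard }A.$$
These weights are bounded. Taking $A=\emptyset$ shows that they sum to zero.

Put $\Omega_i=U_i\cup N_1(U_i)$, and let $\bar\alpha$ be the extension of $\alpha$ to $\Omega_i$ given by (3). By (2), the colourings of the $\Omega_i$ are conditionally independent given all other colours. The conditional law $q_i(\cdot\mid x)$ on $\Omega_i$ depends only on $N_2(U_i)\cup N_3(U_i)$. It gives probability at least $c$ to every compatible colouring.

Let $\mathcal O_i$ be the event that $N_2(U_i)$ is coloured entirely by $o$. On this event every $\bar\alpha$ is compatible. By (3) and Lemma 8(b), $\mu(\bigcap_i\mathcal O_i)\ge c$. Define
$$\phi_i(x)=\mathbf 1_{\mathcal O_i}(x)\sum_\alpha s_i(\alpha)\frac{\mathbf 1[x_{\Omega_i}=\bar\alpha]}{q_i(\bar\alpha\mid x)},\qquad \phi_B=\frac{\prod_i\phi_i}{\mu(\bigcap_i\mathcal O_i)},\qquad\phi_\emptyset=1.$$
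These functions are uniformly bounded. They have two properties.

*Triangularity.* If $\mathrm{wt}(B')\le\mathrm{wt}(B)$, then
$$\mathbb E_\mu[\phi_BX_{B'}]=\mathbb E_\mu[\phi_Bw_{B'}]=\mathbf 1[B=B'].\tag{7}$$
Indeed, condition on the colours outside $\bigcup\Omega_i$, within the event $\bigcap\mathcal O_i$. Integration against $\prod\phi_i$ then makes the substitution (3) on $N_1(U)$ and extracts the coefficient of $X_B$ in $\mathrm{NF}_U$. If $B'$ is supported in $U$, this coefficient is $\mathbf 1[B=B']$. Otherwise the substitution and conditioning strictly lower its weight, so the coefficient is zero. Finally, $w_{B'}-X_{B'}$ is a combination of standard monomials of lower weight.

*Bessel bound.* The function $\phi_i$ has conditional mean zero given the colours outside $\Omega_i$. So $\mathbb E_\mu[\phi_B\phi_{B'}]=0$ if some component of either closure is at distance at least 5 from the other closure. For each $B$, only boundedly many $B'$ remain. The Gram matrix of the $\phi_B$ therefore has bounded norm, and
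$$\sum_B(\mathbb E_\mu[\phi_Bf])^2\le C\,\mathbb E_\mu f^2.\tag{8}$$

Now let $f=\sum a_Bw_B$ be a finite sum. By (7) and (8), the coefficients of largest weight have squared sum at most $C\,\mathbb E_\mu f^2$. Subtract these terms. By the upper bound in Lemma 10, the remainder has $L^2(\mu)$-norm at most $C\|f\|_{L^2(\mu)}$. Repeating over the at most $r+1$ weights gives $\sum a_B^2\le C\,\mathbb E_\mu f^2$. ∎

By Lemmas 10 and 11, we may fix constants $L\ge2K+2$ and $0<c_0\le1$ such that, for all levels and variable orders,
$$M_{\kappa^L}\succeq c_0I\quad\text{on }\mathbb T.\tag{9}$$

## 6. Controlling the negative directions

Now let $\Gamma=G$ be finite and $d$-regular, with large girth $g$. For $\operatorname{diam}B\le L$, define $\kappa^0_B$ by embedding a ball containing $B$ in $\mathbb T$ and taking the cumulant under $\mu$. This is well defined by invariance of $\mu$. Set $\kappa^0_B=0$ otherwise, and write $M=M_{\kappa^0}$.

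We need two facts about $M$.

- **(M1)** $M(B,B')=0$ unless each of $B,B'$ lies in the $L^*$-neighbourhood of the other. The entries are bounded. Hence $\|M\|\le C_0$ for a constant $C_0\ge1$.
- **(M2)** For each fixed $\rho$ and all sufficiently large $g$, the principal submatrix on the monomials in any ball of radius $\rho$ is at least $c_0I$.

The first follows from (5) and Lemma 7. For the second, identify the ball of radius $\rho+K+20$ with a ball in $\mathbb T$. Extend its levels and variable order to all of $\mathbb T$. The normal forms and matrix entries in question then agree on the two graphs, so (9) applies.

**Lemma 12.** There are constants $c_1,C_1>0$ and $R\ge L$ such that the following holds for every $\delta>0$ and all $g\ge g(\delta)$. Let
$$\mathcal C=\{S\in\mathcal B_r: S\ne\emptyset,\ \operatorname{diam}S\le R\}.$$
There is a matrix $F\succeq0$ indexed by $\mathcal C$, with all $F(S,S)\le\delta$, such that for every $a\in\mathcal V$,
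$$\langle a,Ma\rangle\ge c_1\|a\|^2-C_1\mathcal E(a),\qquad\text{where}\quad \mathcal E(a):=\sum_{S,S'\in\mathcal C}F(S,S')\langle\partial_Sa,\partial_{S'}a\rangle.\tag{10}$$

The constants $c_1,C_1,R$ do not depend on $\delta$. This is essential in §7.

*Proof.* Put $\gamma=(c_0/2)^r$, and choose an integer $N$ with $2C_0r/\sqrt N\le\gamma/4$. Let $s_i=10^iL^*$ and $R=s_N$. For $1\le i\le N$, define:

- $\mathcal C_i=\{S\in\mathcal C:\operatorname{diam}S\le s_i\}$;
- $M_i$, the principal submatrix of $M$ on $\mathcal C_i$;
- $\Pi_i$, the spectral projection of $M_i$ onto eigenvalues below $c_0/2$.

Set $F=\sum_{i=1}^N\Pi_i$, extending each summand by zero.

*Step 1: the diagonal is small.* Let $e_S$ be a coordinate vector. By (M1), the computation of $(C_0I-M_i)^me_S$ stays within a ball of radius $R+mL^*$. By (M2), for large $g$ this vector has norm at most $(C_0-c_0)^m$. Its norm is also at least $(C_0-c_0/2)^m\|\Pi_ie_S\|$. So, given any $\delta'>0$, we can choose $m$ and then $g$ so that
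$$\Pi_i(S,S)=\|\Pi_ie_S\|^2\le\delta'\qquad\text{for all }i,S.\tag{11}$$
We will take $\delta'\le\delta/N$.

*Step 2: choose a scale.* Call $B$ *$i$-clean* if no two of its vertices have distance in $(s_i,s_{i+1}]$. Each $B$ fails this for at most $r^2$ values of $i$. Given $a$, we can therefore choose $i\le N$ such that its restriction $a'$ to the $i$-clean sets satisfies $\|a-a'\|^2\le r^2\|a\|^2/N$. Consequently,
$$\|a'\|^2\ge\tfrac34\|a\|^2,\qquad\langle a,Ma\rangle\ge\langle a',Ma'\rangle-\tfrac\gamma4\|a\|^2.\tag{12}$$

*Step 3: factor over clusters.* A clean set splits uniquely into *clusters* from $\mathcal C_i$ at mutual distances greater than $s_{i+1}$. If $B,B'$ are clean, a cluster of either one is within distance $L^*$ of at most one cluster of the other.

By (5), $M(B,B')$ vanishes unless this relation matches the clusters bijectively. In that case it is the product of the entries $M(S,S')$ over matched pairs. Thus $M(B,B')$ is zero if the numbers of clusters differ. Otherwise it is the permanent of the matrix $(M(S,S'))$ indexed by their clusters.

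For $0\le q\le r$, define a symmetric tensor $a^{(q)}$ on $\mathcal C_i^q$. Its entry at $(S_1,\dots,S_q)$ is $a_B$ if this tuple lists the clusters of a clean $B\in\mathcal B_r$, and is zero otherwise. Then
$$\|a'\|^2=\sum_q\frac{\|a^{(q)}\|^2}{q!},\qquad\langle a',Ma'\rangle=\sum_q\frac{\langle a^{(q)},M_i^{\otimes q}a^{(q)}\rangle}{q!}.$$
Let $\Pi_i^{(j)}$ denote $\Pi_i$ acting on the $j$-th tensor factor. Checking on a product eigenbasis gives
$$M_i^{\otimes q}\succeq\gamma I-2C_0^r\sum_{j=1}^q\Pi_i^{(j)}.$$

For clean $B$, define two vectors on $\mathcal C_i$ by
$$y_B(S)=(\partial_Sa)_B,\qquad y'_B(S)=y_B(S)\,\mathbf 1[\operatorname{dist}(S,B)>s_{i+1}],$$
where $\operatorname{dist}(S,\emptyset)=\infty$. The nonzero slices of $a^{(q)}$ in one coordinate are the vectors $y'_B$ for which $B$ has $q-1$ clusters. Each appears $(q-1)!$ times. Hence
$$\langle a',Ma'\rangle\ge\gamma\|a'\|^2-2C_0^r\sum_{B\text{ clean}}\|\Pi_iy'_B\|^2.\tag{13}$$

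*Step 4: remove the cutoff.* The vector $y_B-y_B'$ is supported on sets of diameter at most $R$ within distance $10R$ of $B$. There are at most $C_2$ such sets, with $C_2$ independent of $\delta'$. By (11) and Cauchy–Schwarz,
$$\|\Pi_i(y_B-y'_B)\|^2\le C_2\delta'\|y_B\|^2.$$
Also $\sum_B\|y_B\|^2\le2^r\|a\|^2$, and $\sum_B\|\Pi_iy_B\|^2\le\mathcal E(a)$ because $\Pi_i\preceq F$. Combining these bounds with (12) and (13) gives
$$\langle a,Ma\rangle\ge\tfrac\gamma2\|a\|^2-4C_0^r\big(\mathcal E(a)+2^rC_2\delta'\|a\|^2\big).$$
For small $\delta'$ this is (10), with $c_1=\gamma/4$ and $C_1=4C_0^r$. ∎

## 7. Gaussian smoothing: proof of Theorem 4

We use two standard facts about a polynomial $P$ of degree at most $r$ in independent standard Gaussians:
$$\mathbb E\|\nabla P\|^2\le r\,\mathbb EP^2,\qquad\|P\|_4\le3^{r/2}\|P\|_2.\tag{14}$$
The first is immediate from the Hermite expansion. The second is Gaussian hypercontractivity [J].

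Fix $t>0$ with $t^2=2rC_1/c_1$. Let $\delta\in(0,1)$ be small, and take $F$ from Lemma 12. Let $z$ be a standard Gaussian vector indexed by $\mathcal C$. Put $\xi=tF^{1/2}z$, extended by zero outside $\mathcal C$, and define
$$\tilde{\mathbb E}f=\mathbb E_z\,E_{\kappa^0+\xi}[f].$$
This functional is normalized and satisfies every axiom exactly, because each $E_\kappa$ does.

**Positivity.** Let $\deg f\le D$, and set $h(z)=e^{\Delta_{\kappa^0+\xi}}\mathrm{NF}(f)$. This is a $\mathcal V$-valued polynomial in $z$ of degree at most $r$. By (4),
$$\tilde{\mathbb E}f^2=\mathbb E\langle h,Mh\rangle+\mathbb E\langle h,Zh\rangle,\qquad Z:=M_{\kappa^0+\xi}-M.\tag{15}$$

Since the operators $\partial_S$ commute,
$$\frac{\partial h}{\partial z_T}=t\sum_{S\in\mathcal C}F^{1/2}(S,T)\,\partial_Sh,\qquad\text{so}\qquad\sum_{T\in\mathcal C}\Big\|\frac{\partial h}{\partial z_T}\Big\|^2=t^2\mathcal E(h).$$
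Applying the first inequality in (14) to each coordinate gives $\mathbb E\,\mathcal E(h)\le rt^{-2}\,\mathbb E\|h\|^2$. By (10) and the choice of $t$,
$$\mathbb E\langle h,Mh\rangle\ge\frac{c_1}2\,\mathbb E\|h\|^2.\tag{16}$$

It remains to bound the second term of (15). The family $\kappa^0+\xi$ has range $R$. By (5) and Lemma 7, $Z$ is supported on a fixed symmetric pattern with boundedly many entries in each row. Each entry is a polynomial in boundedly many $\xi_S$, with bounded degree and coefficients and no constant term.

Since $\operatorname{Var}\xi_S\le t^2\delta$, we get $\|Z(B,B')\|_2\le C\sqrt\delta$, with $C$ independent of $\delta$ and $G$. Hölder's inequality and (14) now give
$$|\mathbb E\langle h,Zh\rangle|\le\sum_{B,B'}\|Z(B,B')\|_2\,\|h_B\|_4\,\|h_{B'}\|_4\le C'\sqrt\delta\ \mathbb E\|h\|^2.$$
Choose $\delta$ with $C'\sqrt\delta\le c_1/2$. Then (15) and (16) give $\tilde{\mathbb E}f^2\ge0$.

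**Local statistics.** Let $m$ be a monomial of degree at most $2D$ supported on a star. Since $L\ge2K+2$, no cumulant used in $E_{\kappa^0}[m]$ was truncated. So $E_{\kappa^0}[m]=\mathbb E_pm$. The difference $E_{\kappa^0+\xi}[m]-E_{\kappa^0}[m]$ is a polynomial of the same kind as the entries of $Z$. Its mean is at most $C\sqrt\delta$ in absolute value, which is at most $\varepsilon$ for small $\delta$.

The parameters were chosen in this order: $r,K$; then $L,c_0,C_0$; then $N,R,c_1,C_1,t$; then $\delta$; and finally $g$. None depends on $G$. This proves Theorem 4. ∎
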